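\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem,hyperref}
\setenumerate[1]{label={\arabic*)}}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{que}{Question}
\theoremstyle{definition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{pro}[theo]{Proposition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\newcommand\df[1]{\textbf{#1}}
\newcommand\la\langle
\newcommand\ra\rangle
\newcommand\eps\varepsilon
\newcommand\Z{\mathbb Z}
\newcommand\E{\mathbb E}
\renewcommand\P{\mathbb P}
\newcommand\F{\mathcal F}
\newcommand\I{\mathcal I}
\newcommand\cE{\mathcal E}
\newcommand\cJ{\mathcal J}
\newcommand\cL{\mathcal L}
\newcommand\cM{\mathcal M}
\newcommand\cN{\mathcal N}
\newcommand\cR{\mathcal R}
\newcommand\cS{\mathcal S}
\newcommand\cT{\mathcal T}
\newcommand\cU{\mathcal U}
\newcommand\cV{\mathcal V}
\newcommand\h{\mathbf h}

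\begin{document}

\title{Pointwise Variation of Multiple Averages for Commuting Transformations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the averages of \(f_1(T_1^mx)\cdots f_n(T_n^mx)\) for any number of commuting measure preserving transformations. For all exponents in the open Banach range, their pointwise \(r\)-variation is bounded from \(L^{p_1}\times\dots\times L^{p_n}\) to \(L^p\) for a finite \(r\). As a consequence, the dyadic pieces of the simplex Hilbert transform are pointwise in \(\ell^r\).
\end{abstract}

\section{Introduction}

We prove a pointwise variation inequality for multiple ergodic averages. Our starting point is Weigt's work on restricted Haar functions \cite{weigt}, which was aimed at the dyadic triangular Hilbert transform \cite{ktz}. That operator comes from the problem of controlling the averages of two commuting transformations pointwise and over all scales \cite{dt}. We treat this problem for any number of transformations.

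Let \(T_1,\dots,T_n\) be commuting invertible measure preserving transformations of a \(\sigma\)-finite measure space. For a finite interval \(D\subset\Z\) with \(0\in D\), the \df{average} of \(f=(f_1,\dots,f_n)\) is
\[A_Df(x)=\frac1{|D|}\sum_{m\in D}f_1(T_1^mx)\cdots f_n(T_n^mx).\]
The \df{\(r\)-variation} of the averages is
\[V^rf(x)=\sup_{D_0\subset D_1\subset\dots\subset D_J}\Bigl(\sum_{i=1}^J|A_{D_i}f(x)-A_{D_{i-1}}f(x)|^r\Bigr)^{1/r},\]
where the chain of intervals may depend on \(x\). Our main result is the following.

\begin{theo}\label{theo_main}
For each \(n\geq2\) there is a constant \(C_n\) with the following property. Let \(1<p,p_1,\dots,p_n<\infty\) with \(\frac1p=\sum_j\frac1{p_j}\), and let \(r>C_n\max(p',p_1,\dots,p_n)\). Then
\begin{equation}\label{eq_main}
\|V^rf\|_p\lesssim\|f_1\|_{p_1}\cdots\|f_n\|_{p_n},
\end{equation}
with a constant that depends only on the exponents.
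\end{theo}

The dyadic pieces of the discrete \df{simplex Hilbert transform} are
\[S_kf(x)=\sum_{2^k<|m|\leq2^{k+1}}\frac1m\,f_1(T_1^mx)\cdots f_n(T_n^mx).\]

\begin{cor}\label{cor_main}
For these exponents and \(f_j\in L^{p_j}\), the averages \(A_{[0,N)}f\) converge almost everywhere, and
\[\Bigl\|\Bigl(\sum_{k\geq0}|S_kf|^r\Bigr)^{1/r}\Bigr\|_p\lesssim\prod_j\|f_j\|_{p_j}.\]
In particular \(\bigl\|\sum_{k<L}|S_kf|\bigr\|_p\lesssim L^{1-1/r}\prod_j\|f_j\|_{p_j}\).
\end{cor}

\begin{rem}
The heart of the proof is an estimate for indicator functions, see \eqref{eq_tail}: the number of \(\eps\)-jumps exceeds \(\Lambda\) with probability at most \(C\eps^{-1}\Lambda^{-c}\), where \(C\) and \(c>0\) depend only on \(n\). That \(c\) is independent of \(\eps\) is what gives a finite \(r\). We do not reach the range \(r>2\), and we do not prove that the simplex Hilbert transform is bounded.
\end{rem}

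For one function, \eqref{eq_main} goes back to Bourgain \cite{b89}; see also \cite{jkrw}. For two powers of one transformation, convergence is due to Bourgain \cite{b90} and variation estimates to Do, Oberlin and Palsson \cite{dop}. For general commuting transformations Tao proved convergence in norm \cite{tao}. This was strengthened to norm-variation estimates in \cite{dkst} for \(n=2\), and by van Doorn, Durcik, Roos, Slav\'ikov\'a and Thiele \cite{ddrst} for all \(n\) and \(r>2^{n-1}\). In those estimates the scales do not depend on the point, so they do not imply pointwise convergence. Pointwise convergence has been shown for distal systems \cite{ds} and for powers of a mixing transformation \cite{oai154}. The triangular Hilbert transform and its variation were recently bounded at the symmetric exponent \cite{oai082}. For general \(n\), power cancellation for the simplex Hilbert transform with a fixed truncation was proved in \cite{dkt}. Corollary \ref{cor_main} puts the absolute values of the individual scales inside the norm.

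Section \ref{sec_remarks} records the origin of the ideas we use and the questions that remain.

\section{Proof of the Covering Inequality}\label{sec_cover}

We first show that a function which correlates with a product of the other functions also correlates with a simpler product, taken from a short list. The estimate for the length of the list improves itself. If lists of length \(M\) suffice, then the functions can be encoded by a number of bits that is polynomial in \(\log M\). A combinatorial lemma then turns \(s\) bits into lists of length polynomial in \(s\).

Fix integers \(H\geq n\) and \(K\geq1\). Throughout, \(s\geq H\) is a parameter and \(C,C_0,C_1,\dots\) depend only on \(n\). Let \(G=\Z/2^K\Z\), and equip \(X=G^n\) with the uniform probability \(\P\). For a \df{time} \(0\leq k\leq K\) put \(\ell_k=2^{K-k}\) and \([z]_k=\lfloor z/\ell_k\rfloor\in\Z/2^k\Z\). The level sets of \([\cdot]_k\) are the dyadic intervals of generation \(k\), and \(\la\cdot\ra_I\) is the mean over \(I\). The \df{windows} of \(x\in X\) at time \(k\) are the intervals
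\[\Bigl\{z\Bigm|[z]_k=\beta+\sum_i[x_i]_k\Bigr\},\qquad|\beta|\leq H.\]
They form the set \(\I_k(x)\). One of them contains \(\omega=x_1+\dots+x_n\), and the parent of a window of \(x\) is a window of \(x\).

A \df{face} is a set \(e\subseteq[n]=\{1,\dots,n\}\). Let \(\F^e_k\) be generated by \((x_i)_{i\in e}\) and \(([x_i]_k)_{i\in[n]}\). An \df{\(e\)-list} is an \(\F^e\)-adapted increasing sequence of finite sets \(\cL_k(x)\). Its \df{size} is \(\max_x|\cL_K(x)|\). An \df{\(e\)-label} is an \(e\)-list of size at most one. It is \df{born} when it becomes nonempty, and we identify it with its element. Ordered by arrival, the entries of an \(e\)-list are \(e\)-labels. An \df{\(e\)-function} is an \(e\)-label whose value is a map from \(G\) to a fixed finite \df{alphabet}.

If \(\E|\cL_K|\leq L\), then outside a set of measure \(\delta\) the list agrees with the list of its first \(L/\delta\) entries. We call this \df{truncation}.

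For a fixed \(\jmath\notin e\) the \df{enlargements} of an \(e\)-list are the \(e\)-lists
\[\cL^{(i)}_k(x)=\bigcup_{k'\leq k}\ \bigcup_{|\beta|\leq2iH}\cL_{k'}(x+\beta\ell_{k'}\mathbf e_\jmath).\]
A shift by \(\beta\ell_{k'}\) changes \([\cdot]_{k''}\) by at most \(|\beta|\) if \(k''\leq k'\). Hence
\begin{equation}\label{eq_enl}
(\cL^{(i)})^{(1)}\subseteq\cL^{(i+1)},\qquad\E|\cL^{(i)}_K|\leq(4iH+1)\,\E|\cL_K|.
\end{equation}
The enlargement of a product or an intersection is contained in the product or intersection of the enlargements.

A \df{payoff} is a map \(\Gamma\) from a product of alphabets to \([0,1]\). It is applied to functions pointwise. Maxima over the empty set are \(-1\).

Let \(B_0,\dots,B_d\subseteq[n]\) be disjoint nonempty \df{blocks}, \(d\geq1\). We identify \(f\subseteq\{0,\dots,d\}\) with the face \([n]\setminus\bigcup_{j\notin f}B_j\). We write \(\hat j\) for \(\{0,\dots,d\}\setminus\{j\}\), and \(\widehat{0j}=\hat0\cap\hat j\).

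\begin{pro}\label{pro_cover}
Let \(W\) be a \(\hat0\)-function and \(F_j\) a \(\hat j\)-function for \(1\leq j\leq d\), with alphabets of at most \(2^s\) letters. Let \(\Gamma\) be a payoff. Then there are \(\widehat{0j}\)-lists \(\cV_j\) of size at most \(s^C\) such that, outside a set of measure \(1/s\),
\begin{equation}\label{eq_cover}
\la\Gamma(W,F_1,\dots,F_d)\ra_I\leq\frac1s+\max_{v_j\in(\cV_j)_k}\la\Gamma(W,v_1,\dots,v_d)\ra_I
\end{equation}
for all times \(k\) by which \(W,F_1,\dots,F_d\) are born and all \(I\in\I_k\).
\end{pro}

We prepare the proof with a series of lemmas. The first three use that \(\omega\) is uniformly distributed when all coordinates but one are fixed.

For a real valued \(e\)-function \(h\), let \(\cN_\eps(h)(x)\) be the largest number of disjoint intervals of times \([k,k']\), \(k\leq k'\), such that \(h\) is born by \(k\) and \(|\la h\ra_I-\la h\ra_{I'}|>\eps\) for some \(I\in\I_k(x)\), \(I'\in\I_{k'}(x)\).

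\begin{lem}\label{lem_one}
If \(e\neq[n]\) and \(|h|\leq1\), then \(\E\,\cN_\eps(h)\leq CH^4\eps^{-2}\).
\end{lem}

\begin{proof}
Take \(\jmath\notin e\) and fix the other coordinates. The values of \(x_\jmath\) for which \(h\) is born split into dyadic intervals \(J\) on which the birth time is the generation of \(J\) and the value of \(h\) is constant. From then on all windows lie in a set \(J'\) with \(|J'|\leq(2H+1)|J|\). So we may replace \(h\) by \(h1_{J'}\), and it suffices to show \(\sum_\omega\cN_\eps\leq CH^3\eps^{-2}\|h\|_{\ell^2}^2\) for a fixed function \(h\).

Let \(h_k\) be the dyadic martingale of \(h\). Each counted interval contains an \(\eps/3\)-jump of \(h_k(\omega)\), or a time with \(|h_k(\omega+\beta\ell_k)-h_k(\omega)|>\eps/3\) for some \(|\beta|\leq2H\). The first kind is controlled by the martingale jump inequality. For the second kind, the Haar expansion gives
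\[\|h_k(\cdot+\ell_k)-h_k\|_2\leq C\sum_{i<k}2^{(i-k)/2}\|h_{i+1}-h_i\|_2.\]
The squares of these norms sum to at most \(C\|h\|_2^2\), and Chebyshev's inequality concludes.
\end{proof}

Given a payoff \(\Gamma\), a function \(u\), a list \(\cL\) and \(I\in\I_k\), abbreviate
\[m_I(\cL)=\max_{v\in\cL_k}\la\Gamma(u,v)\ra_I.\]

\begin{lem}\label{lem_select}
Let \(o\) be a face, \(\jmath\notin o\), \(u\) an \(o\)-function, \(\cL\) an \(o\)-list and \(0<\eps<1\). Then there is an \(o\)-list \(\cS\subseteq\cL^{(1)}\) with \(\E|\cS_K|\leq CH^2/\eps\) such that \(m_I(\cS)\geq m_I(\cL)-\eps\) for all windows from the birth of \(u\) on.
\end{lem}

\begin{proof}
Fix the other coordinates, and let \(J,J'\) be as in the previous proof, now for \(u\). For a dyadic \(I\subseteq J'\) let \(\cL[I]\) be the union of the sets \(\cL_k(x)\) over those \(x_\jmath\in J\) and times \(k\) from the birth on for which a window in \(\I_k(x)\) contains \(I\). If \(x_\jmath\in J\) and \(I\in\I_k(x)\), then \(\cL_k(x)\subseteq\cL[I]\subseteq\cL^{(1)}_k(x)\).

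Descend the dyadic trees in \(J'\). At \(I\), select a maximizer of \(\la\Gamma(u,v)\ra_I\) in \(\cL[I]\) if it exceeds by more than \(\eps\) the maximum over the elements selected at ancestors of \(I\). The maximum over the selected elements is a submartingale with values in \([-1,1]\), and each selection raises it by \(\eps\). So the intervals with a selection have total length at most \(2|J'|/\eps\).

Let \(\cS_k(x)\) consist of the elements selected at windows of \(x\) up to time \(k\). This is \(\F^o_k\)-measurable. Each \(I\) is a window for at most \((2H+1)|I|\) values of \(x_\jmath\), which gives the bound on \(\E|\cS_K|\).
\end{proof}

\begin{lem}\label{lem_univ}
Let \(o\) be a face, \(\jmath\notin o\) and \(u\) an \(o\)-function. For \(i\leq b\leq4^n\) let \(g_i\subseteq o\) and let \(\cL_i\) be a \(g_i\)-list. Then there are \(g_i\)-lists \(\cU_i\subseteq\cL_i^{(2)}\) of size at most \(s^C\) with the following property. For any \(g_i\)-functions \(v_i\subseteq\cL_i\), the probability that
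\[\la\Gamma(u,v_1,\dots,v_b)\ra_I>m_I(\cU_1\times\dots\times\cU_b)+1/s\]
for some window after all births is at most \(1/s\).
\end{lem}

\begin{proof}
Say that \(\cM\) beats \(\cM'\) at \(x\) if \(m_I(\cM)>m_I(\cM')+\frac1{2s}\) for some window from the birth of \(u\) on. Given \(o\)-lists \(\cM_0,\dots,\cM_m\), tag their elements by the index of the list and apply Lemma \ref{lem_select} to their union with \(\eps=\frac1{2s}\). If \(\cM_i\) beats \(\bigcup_{i'\neq i}\cM_{i'}^{(1)}\), then \(\cS\) contains an element with tag \(i\). So for independent identically distributed random lists and \(m=\lceil Cs^4\rceil\), symmetry gives
\begin{equation}\label{eq_beat}
\P\Bigl(\cM_0\text{ beats }\bigcup_{i=1}^m\cM_i^{(1)}\Bigr)\leq\frac1{4s}.
\end{equation}

There are finitely many tuples \(v=(v_i)\), and each is an \(o\)-list of size at most one. By \eqref{eq_beat} and the minimax theorem there is a random union \(\cM\) of \(m\) enlarged tuples which every fixed \(v\) beats with probability at most \(\frac1{4s}\). Apply \eqref{eq_beat} to copies of \(\cM\). This gives a deterministic union \(\cU\) of \(m^2\) twice enlarged tuples which \(\cM\) beats with probability at most \(\frac1{4s}\).

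If \(v\) exceeds \(\cU\) by more than \(1/s\) on some window, then \(v\) beats \(\cM\) or \(\cM\) beats \(\cU\). Let \(\cU_i\) be the union of the twice enlarged \(i\)-th components of the \(m^2\) tuples, truncated with total exceptional measure \(\frac1{2s}\).
\end{proof}

The next three lemmas involve no windows.

\begin{lem}\label{lem_clock}
Let \(g_1,\dots,g_q\) be faces with intersection \(c\), where \(2\leq q\leq2^n\). Let \(\cT_i\) be random sets of times with \(\{k\in\cT_i\}\in\F^{g_i}_k\) and \(\E|\cT_i|\leq M\), where \(M\geq2\). Then there are at most \(M^C\) stopping times \(\sigma_l\) of \(\F^c\) such that, outside a set of measure \(1/M\), every interval of times which meets all \(\cT_i\) contains some \(\sigma_l\).
\end{lem}

\begin{proof}
Put \(N_k=\sum_i|\cT_i\cap[0,k]|\), \(\gamma=M^{-C}\) and \(\sigma_1=0\). Let \(\sigma_{l+1}\) be the first \(k>\sigma_l\) such that \(k=K\) or \(\E[N_k-N_{\sigma_l}\mid\F^c_k]>\gamma\). The expected number of finite \(\sigma_l\) is at most \(2+qM/\gamma\).

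Consider an atom of \(\F^c_k\) on which \(\sigma_{l+1}=k\). It fills at least a fraction \(2^{-n}\) of an atom of \(\F^c_{k-1}\). So on it each \(\cT_i\) meets the open interval \((\sigma_l,k)\) with probability at most \(2^n\gamma\). The atom is a product set, and each coordinate outside \(c\) influences at most \(q-1\) of these \(q\) events. Finner's inequality \cite{finner}, which in this situation reads \(\E\prod_i\phi_i\leq\prod_i\|\phi_i\|_{q-1}\), bounds the probability of their intersection by \((2^n\gamma)^{q/(q-1)}\).

Summing over all gaps gives at most \((2+qM/\gamma)(2^n\gamma)^{q/(q-1)}\leq\frac1{2M}\). By Markov's inequality we may keep only the first \(M^C\) stopping times.
\end{proof}

\begin{lem}\label{lem_race}
For \(v\) in a finite set let \(p_k(v)\in[0,1]\) and \(\theta(v)\in\{0,\dots,K,\infty\}\) be random. Put
\[Z=\sum_{\theta(v)<\infty}p_{\theta(v)}(v),\qquad Z^*=\sum_v\max_kp_k(v).\]
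Assume \(\E Z\geq\delta\) and \(\E(Z^*)^2\leq Q\), where \(\delta\leq1\leq Q\). Take independent uniform \df{thresholds} \(t_v\in(0,2Q/\delta)\). Call \df{winner} the first \(v\) to satisfy \(p_k(v)\geq t_v\), with ties broken in a fixed order. Then with probability at least \(\delta^2/(4Q)\) some \(v\) with \(\theta(v)<\infty\) has won by time \(\theta(v)\).
\end{lem}

\begin{proof}
It suffices that \(t_v\leq p_{\theta(v)}(v)\) and that no other threshold is ever reached. With \(R=2Q/\delta\), this has probability at least \(\E\frac ZR(1-\frac{Z^*}R)\geq\frac\delta R-\frac Q{R^2}\).
\end{proof}

The following lemma is the source of the gain.

\begin{lem}\label{lem_labels}
Let \(o\) be a face and let \(\xi_i\) be \(g_i\)-labels whose tuple takes values in a product set with at most \(2^s\) elements. Let \(\cE_k\) be an \(\F^o_k\)-measurable set of tuples, with \(\E\,\#\{k\mid\cE_k\neq\emptyset\}\leq2^s\). Say that labels \df{hit} at time \(k\) if they are born by \(k\) and their tuple lies in \(\cE_k\). If the \(\xi_i\) hit at some time with probability at least \(1/s\), then there are \((g_i\cap o)\)-labels which do so with probability at least \(s^{-C}\).
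\end{lem}

\begin{proof}
We may add \(T=[n]\setminus o\) to every \(g_i\), and merge labels on the same face. We induct on the number of faces \(g\) with \(T\subseteq g\subseteq g_i\) for some \(i\). Without labels there is nothing to prove.

First we make the labels \df{punctual}. Apply Lemma \ref{lem_clock} to the birth time of \(\xi_i\) and the set \(\{k\mid\cE_k\neq\emptyset\}\). This gives \(2^{Cs}\) stopping times \(\sigma_l\) of \(\F^{g_i\cap o}\). Postpone the birth of \(\xi_i\) to the earliest \(\sigma_l\) that is not before it, and append \(l\) to its value. For all \(i\) together this destroys at most half of the hitting probability. Now each value prescribes its own birth time. We keep in \(\cE_k\) only those tuples whose prescribed birth times are at most \(k\). Then the labels are automatically born by \(k\) if their tuple lies in \(\cE_k\).

We shall choose a maximal face \(g\), with label \(\xi\) and set of values \(\Xi\). Call the other labels \df{inner} if their face lies in \(g\), and \df{outer} otherwise. Let \(V\) be the tuple of inner labels and \(\zeta\) that of outer labels. We shall construct
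\begin{itemize}
\item a tuple \(\mathbf w\), with at most \(2^{s^C}\) values, consisting of \(V\) and of additional labels on faces \(g'\) with \(T\subseteq g'\subsetneq g\),
\item for each value \(w\) of \(\mathbf w\) a \((g\cap o)\)-label \(\lambda_w\),
\end{itemize}
such that with probability \(s^{-C}\) there is a time \(k\) by which \(\mathbf w,\zeta,\lambda_{\mathbf w}\) are born and at which \((\lambda_{\mathbf w},V,\zeta)\in\cE_k\). This is a hitting problem for \((\mathbf w,\zeta)\) with an \(\F^o_k\)-measurable target, which is empty whenever \(\cE_k\) is. The induction hypothesis replaces \((\mathbf w,\zeta)\) by \((\tilde{\mathbf w},\tilde\zeta)\). Then \(\lambda_{\tilde{\mathbf w}}\), born once both \(\tilde{\mathbf w}\) and \(\lambda_{\tilde{\mathbf w}}\) are, is the required replacement for \(\xi\).

\emph{Case 1: there is only one maximal face \(g\).} Then there are no outer labels. Take \(\mathbf w=V\), and treat ``never born'' as an additional value. Put
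\[p^w_k(v)=\frac{\P(\xi=v,\ V=w\mid\F^{g\cap o}_k)}{\P(V=w\mid\F^{g\cap o}_k)},\]
and let \(\theta(v,w)\) be the first \(k\) with \((v,w)\in\cE_k\). Consider the set where the birth times prescribed by \((v,w)\) are at most \(k\). It is \(\F_k^{g\cap o}\)-measurable, and on it both events in this quotient belong to \(\F^g_k\). Since \(\P\) is a product measure, their conditional probabilities there do not change if \(\F^{g\cap o}_k\) is replaced by \(\F^o_k\). So the hitting probability equals \(\E Z\), with \(Z\) formed from \(p_k=p^V_k\) and \(\theta(\cdot,V)\).

Each \(p_k(v)\) is a martingale for \(\mathcal G_k=\F^{g\cap o}_k\vee\sigma(V)\). Doob's inequality gives
\[\E\Bigl[\max_{k'\geq k}p_{k'}(v)\Bigm|\mathcal G_k\Bigr]\leq p_k(v)\Bigl(1+\ln\frac1{p_k(v)}\Bigr).\]
Hence \(Z_k^*=\sum_v\max_{k'\leq k}p_{k'}(v)\), with \(Z^*_{-1}=0\), satisfies \(\E[Z^*_K-Z^*_{k-1}\mid\mathcal G_k]\leq Cs\), and
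\[\E(Z^*)^2\leq2\,\E\sum_k(Z_k^*-Z^*_{k-1})(Z^*_K-Z^*_{k-1})\leq Cs^2.\]
Fix good thresholds in Lemma \ref{lem_race}, and let \(\lambda_w\) be the winner for \(p^w\), born when it wins.

\emph{Case 2: there are several maximal faces.} Let \(c\) be their intersection. For maximal \(g\) let \(\tau_g\) be the time by which all labels on faces inside \(g\) are born. Apply Lemma \ref{lem_clock} to the times \(\tau_g\) with \(M=Cs\). By pigeonholing there are a maximal face \(g\) and a stopping time \(\sigma\) of \(\F^c\) such that, with probability \(\delta\geq s^{-C}\),
\begin{equation}\label{eq_early}
\tau_g\leq\sigma\quad\text{and the labels hit at a time }k\geq\sigma.
\end{equation}
We make \(\sigma\) punctual as above. Thus, after halving \(\delta\), we have \(\sigma=\sigma_\iota\), where \(\iota\) is a \(c\)-label born at \(\sigma\) with at most \(2^{Cs}\) values, and the \(\sigma_l\) are stopping times of \(\F^{c\cap o}\).

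Let \(m=\lceil2\delta^{-1}\log_2|\Xi|\rceil\) and take independent uniform seeds \(y^1,\dots,y^m\in X\). Where \(\sigma<\infty\), define \(x^i\in X\) by \(x^i_j=x_j\) for \(j\in g\), and by
\[[x^i_j]_\sigma=[x_j]_\sigma,\qquad x^i_j\equiv y^i_j\pmod{\ell_\sigma}\]
for \(j\notin g\). Put \(x^0=x\) and \(A=\{\tau_g\leq\sigma<\infty\}\). On each atom of \(\F^g_\sigma\) in \(A\), the points \(x^0,\dots,x^m\) are independent and uniform, while \(\xi\) and \(V\) are constant. On \(A\) let \(\theta_i(v)\) be the first \(k\geq\sigma\) with \((v,V,\zeta(x^i))\in\cE_k(x^i)\). Define probability vectors on \(\Xi\) by
\[p_k(v)\propto2^{\#\{1\leq i\leq m\,\mid\,\theta_i(v)\leq k\}},\qquad p^+_k(v)\propto2^{\#\{0\leq i\leq m\,\mid\,\theta_i(v)\leq k\}}.\]
Call the normalizing sums \(N_k\) and \(N_k^+\). Both equal \(|\Xi|\) for \(k=-1\), and \(p_k\geq p_k^+/2\). Off \(A\) put \(p_k=0\).

With \(n_k(v)=\#\{0\leq i\leq m\mid\theta_i(v)=k\}\), Jensen's inequality gives
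\[\frac{N^+_{k-1}}{N^+_k}=\sum_vp_k^+(v)2^{-n_k(v)}\geq2^{-\sum_vp^+_k(v)n_k(v)}.\]
Multiplying over \(k\) we obtain
\[\sum_{i=0}^m\ \sum_{\theta_i(v)<\infty}p^+_{\theta_i(v)}(v)\geq\log_2\frac{N^+_K}{|\Xi|}\geq\#\{i\mid\theta_i(\xi)<\infty\}-\log_2|\Xi|.\]
By exchangeability and \eqref{eq_early}, the quantity \(Z\) formed from \(p_k\) and \(\theta_0\) has \(\E Z\geq\delta/4\). Moreover
\[Z^*\leq1+\sum_k\frac{N_k-N_{k-1}}{N_k}\leq1+\ln\frac{N_K}{|\Xi|}\leq1+m.\]
By Lemma \ref{lem_race} we can fix seeds and thresholds such that, with probability \(s^{-C}\), the winner \(v\) has won by time \(\theta_0(v)<\infty\).

It remains to express the winner through labels on smaller faces. Let \(\zeta_l\) be an outer label, on the face \(g_l\). Enter the pair \((i,\zeta_l(x^i))\), \(1\leq i\leq m\), into a list as soon as \(\sigma\) has passed and \(\zeta_l\) is born at \(x^i\). This is a list on the face \(c\cup(g\cap g_l)\). That face is a proper subset of \(g\), because \(c\) and \(g_l\) lie in a maximal face other than \(g\). At the cost of a factor \((m+1)^{2^n}\) in probability, we may assume that the list has a fixed number of entries at time \(\theta_0(v)\). Let \(\chi_l\) be the label consisting of that many first entries, and put \(\mathbf w=(V,\iota,(\chi_l)_l)\).

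For a value \(w\) define \(p_k^w\) like \(p_k\), using the values of \(V\) and \(\iota\) given by \(w\), and counting only those \(i\) for which \(w\) gives all of \(\zeta(x^i)\). This is \(\F_k^{g\cap o}\)-measurable. By punctuality the omitted \(i\) do not contribute up to time \(\theta_0(v)\), so until then \(p^{\mathbf w}_k=p_k\). Let \(\lambda_w\) be the winner for \(p^w\).
\end{proof}

We now translate Lemma \ref{lem_labels} back to windows. A \df{marked set} is a set \(E\subseteq X\) together with a time \(k(x)\) and a window \(I(x)\in\I_{k(x)}(x)\) for each \(x\in E\). We write \(\la\cdot\ra\) for \(\la\cdot\ra_{I(x)}\). A \df{choice} \(u\) assigns to each \(x\in E\) a map from \(G\) to a fixed alphabet. We write \(u\in\cL\) if \(u(x)\in\cL_{k(x)}(x)\) for all \(x\in E\), and \(|u|_e\) for the least size of an \(e\)-list with \(u\in\cL\).

Thus \(|u|_e=1\) means that \(u\) is given by an \(e\)-function which is born by time \(k(x)\). Always \(|u|_{[n]}=1\). By pigeonholing, \(|u|_e=1\) on a subset of measure at least \(\P(E)/|u|_e\).

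\begin{lem}\label{lem_move}
Let \(o\) be a face, \(\jmath\notin o\), and let \(u\) be a choice on \(E\) with \(|u|_o=1\). For \(i\leq b\leq4^n\) let \(u_i\) be a choice with \(|u_i|_{g_i}=1\) and \(u_i\in\cL_i\), where \(\cL_i\) is a \((g_i\cap o)\)-list of size at most \(2^s\). After discarding a set of measure \(1/s\) from \(E\), there are choices \(v_i\in\cL_i^{(2)}\) with \(|v_i|_{g_i\cap o}\leq s^C\) and
\[\la\Gamma(u,v_1,\dots,v_b)\ra\geq\la\Gamma(u,u_1,\dots,u_b)\ra-1/s.\]
\end{lem}

\begin{proof}
Apply Lemma \ref{lem_univ} with the faces \(g_i\cap o\) and the parameter \(s^{C_1}\), and put \(\cU=\prod\cU_i\). It suffices to show that \(\la\Gamma(u,u_1,\dots,u_b)\ra>m_{I(x)}(\cU)+1/s\) holds on a subset of \(E\) of measure at most \(1/s\). Assume the contrary.

For a tuple \(\pi\) of positions in the lists \(\cL_i\) let \(u_\pi\) be the tuple of the corresponding entries. Once \(u\) and \(u_\pi\) are born, put
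\[D_k(\pi)=\max_{I\in\I_k}\bigl(\la\Gamma(u,u_\pi)\ra_I-m_I(\cU)\bigr).\]
A run of \(\pi\) starts when \(D_k(\pi)>1/s\) and lasts as long as \(D_k(\pi)>\frac1{2s}\). Between the start of a run and the first time after it, either \(\cU\) grows, or \(\Gamma(u,v)\) has a \(\frac1{4s}\)-jump for \(v=u_\pi\) or for an entry \(v\) of \(\cU\). By Lemma \ref{lem_one} the expected number of runs of \(\pi\) is at most \(s^{CC_1}\).

Let \(\cE_k\) be the set of those \(\pi\) which are in a run at time \(k\), and for which this is the last time of the run with positive probability given \(\F^o_k\). That probability is then at least \(2^{-n}\). Hence the expected number of times with \(\cE_k\neq\emptyset\) is at most \(2^{n+bs}s^{CC_1}\).

The position of \(u_i\) in \(\cL_i\) is a \(g_i\)-label. By our assumption these labels hit with probability at least \(1/s\), namely at the end of the run that contains \(k(x)\). Lemma \ref{lem_labels}, with parameter \(CC_1s\), gives \((g_i\cap o)\)-labels which hit with probability at least \((CC_1s)^{-C}\). The entries at these positions are \((g_i\cap o)\)-functions which exceed \(\cU\) by more than \(\frac1{2s}\) on some window. For large \(C_1\) this contradicts Lemma \ref{lem_univ}.
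\end{proof}

Let \(M_d(s)\) be the least size of lists with which the conclusion of Proposition \ref{pro_cover} holds for all blocks, functions and payoffs. Put
\[\kappa=\sup_{s\geq H}s^{-1}\log_2M_d(s).\]
The lists of all functions show \(\kappa\leq|G|\).

Fix \(W\) and \(\Gamma\) as in the proposition. A \df{type} is a pair \((f,o)\) with \(f\subseteq o\subseteq\hat j\) for some \(j\geq1\). A \df{system of level \(s\)} consists of the following.
\begin{enumerate}
\item A marked set \(E\) with \(\P(E)\geq1/s\), on which \(W\) is born and has at most \(2^s\) letters.
\item For some types, a choice \(u_{f,o}\) with at most \(2^s\) letters, \(|u_{f,o}|_o=1\) and \(|u_{f,o}|_f\leq2^s\). If the type \((\hat j,\hat j)\) occurs, then no other type with \(o=\hat j\) occurs.
\item Fixed maps \(\gamma_j\), which define \(\tilde F_j=\gamma_j(u_{f,o}:o\subseteq\hat j)\) pointwise.
\end{enumerate}
The \df{value} of the system at \(x\in E\) is \(\la\Gamma(W,\tilde F_1,\dots,\tilde F_d)\ra\). We order the types lexicographically by \((|f|,|o|)\), where \(f\) and \(o\) are read as subsets of \(\{0,\dots,d\}\).

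\begin{lem}\label{lem_elim}
Assume Proposition \ref{pro_cover} for all smaller \(d\). In a system of level \(s\geq\kappa\), let \((f,o)\) be a largest type with \(0\in f\). Then on a subset of \(E\) there is a system of level \(s^C\) in which \((f,o)\) is replaced by smaller types, and whose value is lower by at most \(1/s\).
\end{lem}

\begin{proof}
Fix \(\jmath\notin o\). Let \(U=u_{f,o}\). Let \(R\) be the tuple of the choices \(u_{f,o'}\) with \(o'\neq o\), and let \(\cL_{o'}\) be an \(f\)-list of size at most \(2^s\) that contains \(u_{f,o'}\). By maximality \(o'\cap o\subsetneq o\).

Every remaining type \((f',o')\) has \(j\notin f'\) for some \(j\in f\). So we can group \(W\) and the remaining choices into \(Y=(Y_j)_{j\in f}\) with \(|Y_j|_{\hat j}\leq2^{Cs}\). If \(|f|=d\), then \(f=o\) and \(R\) is empty, and by 2) we can arrange \(|Y_j|_{\hat j}=1\). The value has the form \(\la\Gamma'(U,R,Y)\ra\) for a payoff \(\Gamma'\).

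We predict \(U\) by multiplicative weights. Put \(\eta=\frac1{6s}\). For a word \(\h=(h_1,\dots,h_b)\) in the letters of \((R,Y)\), define a probability vector on the letters \(\upsilon\) of \(U\) and its loss by
\[p_\h(\upsilon)\propto\exp\Bigl(\eta\sum_i\Gamma'(\upsilon,h_i)\Bigr),\qquad L(\upsilon,\h)=-\ln p_\h(\upsilon).\]
Let \(\Delta(\upsilon,\h,h)=\Gamma'(\upsilon,h)-\sum_{\upsilon'}p_\h(\upsilon')\Gamma'(\upsilon',h)\). From \(e^t\leq1+t+t^2\) on \([0,1]\) we get
\begin{equation}\label{eq_loss}
L(\upsilon,(\h,h))\leq L(\upsilon,\h)-\eta\Delta(\upsilon,\h,h)+\eta^2.
\end{equation}
Our words will have length at most \(36s^3+1\). Then \(0\leq L\leq8s^2\), so that \(1-L/(8s^2)\) is a payoff.

At stage \(b\) we have, on a subset of \(E\), a choice \(\h=(R^i,Y^i)_{i\leq b}\) with these properties.
\begin{enumerate}[label=(\alph*)]
\item \(\la L(U,\h)\ra\leq s-b\eta^2\).
\item \(|\h|_o\leq s^{C_2}\) and \(|\h|_f\leq2^{s^{C_2}}\).
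\item \(R^i_{o'}\in\cL_{o'}^{(2b)}\cap\cR_{i,o'}^{(2b)}\), where \(\cR_{i,o'}\) is an \((o'\cap o)\)-list of size at most \(s^{C_2}\).
\item \(Y^i_j\in\cV_{i,j}^{(3b)}\), where \(\cV_{i,j}\) is an \((f\setminus\{j\})\)-list of size at most \(2^{s^{C_3}}\).
\end{enumerate}
We start with the empty word. A point stops at stage \(b\) if
\begin{equation}\label{eq_stop}
\la\Delta(U,\h,(R,Y))\ra\leq5\eta.
\end{equation}
At the other points, appending \((R,Y)\) to \(\h\) lowers \(\la L\ra\) by at least \(4\eta^2\), by \eqref{eq_loss}. We then make three replacements, each of which raises \(\la L\ra\) by at most \(\eta^2\). Each replacement and each truncation discards a set of measure \(s^{-C_0}\), where \(C_0\) is so large that at most \(\frac1{2s}\) is discarded in total.

\emph{First we replace \(Y\).} For each combination of an entry of an \(f\)-list for \((U,\h,R)\) with entries of \(\hat j\)-lists for the \(Y_j\), we use \eqref{eq_cover}. The blocks are \(\bigcup_{j\notin f}B_j\), in the role of \(B_0\), and \(B_j\) for \(j\in f\). As parameter we take \(s^C\) times the number of combinations.

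If \(|f|<d\), there are at most \(2^{s^C}\) combinations, and the induction hypothesis gives lists of size at most \(2^{s^C}\). If \(|f|=d\), there are at most \(s^{C_2}\) combinations, and we get lists of size \(M_d(s^C)\leq2^{\kappa s^C}\). In both cases, taking unions gives lists \(\cV_{b+1,j}\) as in (d), and we replace \(Y\) by a choice \(Y^{b+1}\) from them.

\emph{Second we replace \((Y^1,\dots,Y^{b+1})\).} By (c), \eqref{eq_enl} and truncation, the tuple \((U,R^1,\dots,R^b,R)\) lies in an \(f\)-list of size \(2^{s^{C_1}}\), where \(C_1\) does not depend on \(C_2\) or \(C_3\). For each of its entries apply Lemma \ref{lem_select}, on the face \(f\), to the list \(\prod_{i,j}\cV_{i,j}^{(3b)}\). Take the union of the results and truncate. The new \((Y^1,\dots,Y^{b+1})\) lies in an \(f\)-list of size \(2^{2s^{C_1}}\) which is contained in \(\prod_{i,j}\cV_{i,j}^{(3b+1)}\).

\emph{Third we apply Lemma \ref{lem_move}} with \(u=U\) to the following choices.
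\begin{itemize}
\item The tuple \((Y^1,\dots,Y^{b+1})\), on the face \([n]\), with the list just found.
\item The tuple \((R^1,\dots,R^b)\), on the face \([n]\), with the product of the truncated lists in (c).
\item Each component \(u_{f,o'}\) of \(R\), on the face \(o'\), with the list \(\cL_{o'}\).
\end{itemize}
The replacement of \(R\) is \(R^{b+1}\), and it lies in short \((o'\cap o)\)-lists \(\cR_{b+1,o'}\). After truncation (a)--(d) hold at stage \(b+1\). The constant \(C_2\) depends only on \(C_0\) and \(C_1\), and \(C_3\) only on these and \(C_2\). So no constant grows with \(b\).

By (a) and \(L\geq0\), every point that is not discarded stops at a stage \(b\leq36s^3\). Pigeonholing and (b) give a subset of measure \(s^{-C}\) on which \(b\) is constant, \eqref{eq_stop} holds and \(|\h|_o=1\). We now write \(\h\) in terms of smaller types.

After truncation, \((Y^i_j)_{i\leq b}\) has type \((f\setminus\{j\},o)\) by (d). Next truncate the \((o'\cap o)\)-list \(\cL_{o'}^{(2b)}\cap\bigcup_i\cR_{i,o'}^{(2b)}\) to size \(s^C\), and truncate \(\cL_{o'}^{(2b)}\) to size \(2^{Cs}\). By pigeonholing, the former list has a fixed number of entries at time \(k(x)\). The tuple of these entries has type \((f,o'\cap o)\). The positions of all \(R^i_{o'}\) in these tuples form a constant function with at most \(2^{s^C}\) letters, of type \((\emptyset,o)\). Pointwise, \(\h\) is a fixed function of these choices.

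Finally choose a map \(\gamma\) from words to letters of \(U\) at random, with \(\gamma(\h)\) distributed according to \(p_\h\). By \eqref{eq_stop}, at each point the expectation of \(\la\Gamma'(\gamma(\h),R,Y)\ra\) is at least the old value minus \(5\eta\). Since \(0\leq\Gamma'\leq1\), this quantity is at least the old value minus \(6\eta\) with probability at least \(\eta\). So some \(\gamma\) achieves this on a fraction \(\eta\) of our subset. Replace \(U\) by \(\gamma(\h)\) in every \(\tilde F_j\), and merge choices of the same type. All new types have their second face inside \(o\), so 2) and 3) persist.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro_cover}]
We induct on \(d\). For \(d=1\) the hypothesis of Lemma \ref{lem_elim} is empty. Put \(s_0=\kappa+2\cdot4^ns\).

Let \(E\) be any marked set with \(\P(E)\geq1/s\) on which \(W\) and the \(F_j\) are born. The \(F_j\), with types \((\hat j,\hat j)\), form a system of level \(s_0\). At most \(3^n\) applications of Lemma \ref{lem_elim} lead to a system of level \(s_0^C\) in which all types have \(0\notin f\). Then \(|\tilde F_j|_{\hat j}=1\) and \(|\tilde F_j|_{\widehat{0j}}\leq2^{s_0^C}\). Apply Lemma \ref{lem_move} with \(o=\hat0\) and \(u=W\), and pigeonhole. We obtain \(\widehat{0j}\)-functions \(v_j\) such that
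\begin{equation}\label{eq_inv}
\la\Gamma(W,v_1,\dots,v_d)\ra\geq\la\Gamma(W,F_1,\dots,F_d)\ra-\frac1{2s}
\end{equation}
on a subset of \(E\) of measure at least \(s_0^{-C_4}\), on which they are born.

Now let \(\cV_j\) be the lists from Lemma \ref{lem_univ} for \(u=W\), the \(\widehat{0j}\)-lists of all functions, and the parameter \(2s_0^{C_4}\). If \eqref{eq_cover} failed on a set of measure more than \(1/s\), we could mark that set by the offending windows. Then \eqref{eq_inv} would contradict Lemma \ref{lem_univ}. Hence
\[M_d(s)\leq(\kappa+2\cdot4^ns)^C.\]
By the definition of \(\kappa\) this implies \(\kappa\leq C\log(2+\kappa)\). Since \(\kappa\) is finite, \(\kappa\leq C\), and so \(M_d(s)\leq s^C\).
\end{proof}

\section{Proof of the Jump Inequality}

\begin{pro}\label{pro_jump}
Let \(1\leq b\leq n\), and for \(j\leq b\) let \(F_j\) be an \(([n]\setminus\{j\})\)-function with alphabet \(\{0,1\}\). Then, counting from the time at which all \(F_j\) are born,
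\[\P\bigl(\cN_{1/s}(F_1\cdots F_b)>s^C\bigr)\leq1/s.\]
\end{pro}

\begin{proof}
For \(b=1\) this follows from Lemma \ref{lem_one}. Let \(b>1\), and put \(e=[n]\setminus\{b\}\), \(\Phi=F_1\cdots F_{b-1}\), \(\eta=1/\lceil6s\rceil\) and \(Q=3\eta^{-2}\). All exceptional sets below are chosen with total measure at most \(1/s\).

We construct \(e\)-lists \(\Psi_0=\{0\},\Psi_1,\dots,\Psi_Q\) of functions with values in \(\eta\Z\cap[-3/\eta,3/\eta]\). Given \(\Psi_i\), apply Proposition \ref{pro_cover} to \(W=F_b-\psi\) for each entry \(\psi\). Use the blocks \(B_0=\{b\}\) and \(B_j=\{j\}\), and payoffs affine in \(\pm W\Phi\). We get \((e\setminus\{j\})\)-lists \(\cV_{i,j}\) such that, with \(\cV_i\) the list of the products \(v=\prod_{j<b}v_j\) of their entries,
\begin{equation}\label{eq_res}
|\la(F_b-\psi)\Phi\ra_I|\leq\eta+\max_{v\in\cV_i}|\la(F_b-\psi)v\ra_I|.
\end{equation}
Then apply Lemma \ref{lem_select}, with \(u=F_b\), to the list of all \(\psi\pm\eta v\), and truncate. This gives a list \(\Psi_{i+1}\) which contains a minimizer of the mean square distance to \(F_b\) up to an error \(\eta^2/2\), on every window.

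The size in Lemma \ref{lem_select} does not depend on the given list. So all \(\Psi_i\) and \(\cV_{i,j}\) have size at most \(s^C\), uniformly in \(i\). Every entry of \(\Psi_i\) has the form \(\eta\sum_{l<i}\pm\prod_jv_{l,j}\) with \(v_{l,j}\in\cV_{l,j}^{(Q)}\). We truncate these enlargements to size \(s^C\).

For each window \(I\in\I_k\) there are \(i<Q\) and \(\psi\in(\Psi_i)_k\) for which the maximum in \eqref{eq_res} is at most \(\eta\). Otherwise \(\min_{\psi\in\Psi_i}\la(F_b-\psi)^2\ra_I\) would start at most \(1\) and drop by \(\eta^2/2\) in each of \(Q\) steps.

Let \(I'\in\I_{k'}\) with \(k'\geq k\). Assume that no list grows during \((k,k']\), and that between \(I\) and \(I'\)
\begin{itemize}
\item the means of all \((F_b-\psi)v\), \(v\in\cV_i\), change by at most \(\eta\),
\item the means of all \(\prod_{j<b}F_jv_j\), \(v_j\in\cV_{l,j}^{(Q)}\), change by at most \(\eta^2/3\).
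\end{itemize}
By \eqref{eq_res}, the mean of \((F_b-\psi)\Phi\) is at most \(2\eta\) in modulus on \(I\) and at most \(3\eta\) on \(I'\). The mean of \(\psi\Phi\) changes by at most \(Q\eta^3/3=\eta\). So the mean of \(F_b\Phi\) changes by at most \(6\eta\leq1/s\).

Hence \(\cN_{1/s}(F_b\Phi)\) is at most the total number of list entries plus the jump counts of \(s^C\) functions. Those of the first kind are \(e\)-functions bounded by \(Cs\), and Lemma \ref{lem_one} applies. Those of the second kind are covered by the induction hypothesis with parameter \(s^C\).
\end{proof}

\section{Proof of the Variation Inequality}

Let \(\cJ_\eps(x)\) be the largest number of pairs in a chain \(D_1\subset D_1'\subseteq D_2\subset D_2'\subseteq\cdots\) with \(|A_{D_i}f(x)-A_{D_i'}f(x)|>\eps\). By monotone convergence we may restrict to intervals of length at most some \(N_0\), as long as no bound depends on \(N_0\). Let \(0<\eps<1\) and \(\Lambda\geq1\).

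\begin{lem}\label{lem_tail}
Let \(2^K\geq N_0\), let the \(T_j\) be the coordinate shifts on \(X\), and let the \(f_j\) be indicator functions. Then there is \(c=c(n)>0\) with
\begin{equation}\label{eq_tail}
\P(\cJ_\eps\geq\Lambda)\leq C\eps^{-1}\Lambda^{-c}.
\end{equation}
\end{lem}

\begin{proof}
The function \(F_j(x)\colon z\mapsto f_j(x+(z-\omega)\mathbf e_j)\) does not depend on \(x_j\), and \(A_Df(x)\) is the mean of \(\prod_jF_j(x)\) over \(\omega+D\).

Put \(L=\lceil16/\eps\rceil\) and \(H=L+n\). Let \(k(D)\) be the largest time with \(|D|\leq L\ell_k\). Then \(\omega+D\) is a union of windows of generation \(k(D)\), up to a fraction \(4/L\) of its points. So \(A_Df\) is within \(\eps/4\) of a convex combination of means over these windows. Hence an \(\eps\)-jump from \(D\) to \(D'\) gives an \(\eps/2\)-jump between windows of the generations \(k(D')\leq k(D)\).

Such a jump forces \(|D'|>(1+\eps)|D|\), and \(|D''|>2L|D'|\) implies \(k(D'')<k(D')\). Keeping only every \(\lceil C\eps^{-2}\rceil\)-th pair therefore leaves disjoint intervals of times. Thus \(\cJ_\eps\leq C\eps^{-2}\cN_{\eps/2}(\prod_jF_j)\). Proposition \ref{pro_jump} gives \(\P(\cJ_\eps>s^C)\leq1/s\) for all \(s\geq H\), which implies \eqref{eq_tail}.
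\end{proof}

\begin{proof}[Proof of Theorem \ref{theo_main}]
By Calder\'on's transference principle \cite{calderon} and H\"older's inequality it suffices to treat the coordinate shifts on \(\Z^n\). First let \(f_j=1_{E_j}\) for finite nonempty sets \(E_j\). Put \(m_+=\max_j|E_j|\), \(m_-=\min_j|E_j|\) and \(Z=\{\cJ_\eps\geq\Lambda\}\).

Let \(M_j\) be the Hardy--Littlewood maximal operator in the \(j\)-th variable. On \(Z\) we have \(M_j1_{E_j}>\eps\) for every \(j\). Hence
\begin{equation}\label{eq_min}
|Z|\leq C\eps^{-1}m_-.
\end{equation}

For a second bound, embed the configuration into \(X\) with \(K\) very large. Take \(q=\lfloor\eps|X|/(C_5m_+)\rfloor\) independent uniform points \(a_l\in X\), and put \(E_j'=\bigcup_l(E_j+a_l)\). Call \(l\) good for \(x\) if \(x\in Z+a_l\) and, for every \(j\), the maximal function \(M_j\) of \(\bigcup_{l'\neq l}(E_j+a_{l'})\) is at most \(\eps/(4n)\) at \(x\).

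For large \(C_5\), the maximal inequality and independence show that \(l\) is good for \(x\) with probability at least \(|Z|/(2|X|)\). At most one \(l\) is good for \(x\), because \(x\in Z+a_l\) forces \(M_11_{E_1+a_l}(x)>\eps\). If \(l\) is good, then the averages for the \(E_j'\) and for the \(E_j+a_l\) differ by at most \(\eps/4\) at \(x\). So the former have \(\cJ_{\eps/2}(x)\geq\Lambda\). Lemma \ref{lem_tail} gives \(q|Z|/(2|X|)\leq C\eps^{-1}\Lambda^{-c}\), that is,
\begin{equation}\label{eq_max}
|Z|\leq C\eps^{-2}\Lambda^{-c}m_+.
\end{equation}

Put \(C_n=1/c\). By the assumption on \(r\) there is \(\theta\) with
\[\frac p{cr}<\theta<\min\Bigl(p-1,\frac p{p_1},\dots,\frac p{p_n}\Bigr).\]
The geometric mean of \eqref{eq_min} and \eqref{eq_max} yields
\[|Z|\lesssim\eps^{-1-\theta}\Lambda^{-c\theta}m_+^\theta m_-^{1-\theta}\leq\eps^{-1-\theta}\Lambda^{-c\theta}\prod_j|E_j|^{p/p_j}.\]
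Since \(c\theta>p/r\), we get \(\|\cJ_\eps^{1/r}\|_p\lesssim\eps^{-(1+\theta)/p}\prod_j|E_j|^{1/p_j}\). Sorting the increments by size gives \(V^rf\leq\sum_{l\geq1}2^{1-l}\cJ_{2^{-l}}^{1/r}\). Because \(1+\theta<p\), the norms are summable, and \eqref{eq_main} holds for indicator functions.

By the layer cake formula and sublinearity, the same bound holds whenever \(|f_j|\leq1_{E_j}\). For fixed \(r\), the condition on the exponents is open. Linearize \(V^r\) and pair it with a function \(f_0\). The resulting \((n+1)\)-linear form is bounded by a constant times \(\prod_{j=0}^n|E_j|^{\alpha_j}\) whenever \(|f_j|\leq1_{E_j}\), for all \(\alpha\) near \((\frac1{p'},\frac1{p_1},\dots,\frac1{p_n})\) with \(\sum_j\alpha_j=1\). The multilinear Marcinkiewicz theorem, see \cite{janson} or \cite[Chapter 3]{thiele}, states that such bounds imply boundedness on \(\prod_j\ell^{1/\alpha_j}\) at interior points. Its constant does not depend on the linearization, and \eqref{eq_main} follows.
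\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_main}]
A sequence of finite variation converges. For the second statement fix \(x\), and let \(\phi(m)=\prod_jf_j(T_j^mx)\) and \(N=2^k<N'\leq2N\). Let \(a,a',a''\) be the averages over \([-N,N]\subset[-N,N']\subset[-N',N']\). Then
\[\sum_{N<m\leq N'}\bigl(\phi(m)-\phi(-m)\bigr)=(2N+1)(a'-a)+(2N'+1)(a'-a'').\]
Summation by parts gives \(|S_kf(x)|\leq5(|a'-a|+|a''-a'|)\) for some \(N'\). The intervals for different \(k\) form a single chain, so \((\sum_k|S_kf|^r)^{1/r}\leq10V^rf\). The last claim follows by H\"older's inequality.
\end{proof}

\section{Remarks}\label{sec_remarks}

\subsection{The Size of the Exponent \texorpdfstring{\(r\)}{r}}

Already for one function the variation inequality requires \(r>2\); see \cite{jw}. Our constant \(C_n\) is effective but very large. Each type removed in Lemma \ref{lem_elim} and each face removed in Lemma \ref{lem_labels} raises the parameter \(s\) to a power, and we made no attempt to optimize this. The dependence of \(r\) on the exponents comes from the tail in \eqref{eq_tail}, which is only polynomial in \(\Lambda\).

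\subsection{Further Remarks on the Proof}

Reducing a function to products of functions of fewer variables is the scheme of Tao's proof of norm convergence \cite{tao}. The new difficulty is that an exceptional scale may be shared by very few points, and that the simpler functions may have to change at times which depend on some of the coordinates. This is why lists are adapted to faces.

Several tools are borrowed from other fields. The estimate in Case 2 of Lemma \ref{lem_labels} is the regret bound for multiplicative weights \cite{fs}. Its use in Lemma \ref{lem_elim}, to simulate one function from test functions, follows \cite{ttv,jp}. The minimax argument in Lemma \ref{lem_univ} is that for stable lotteries \cite{cjmw}, and the passage to a deterministic list is in the spirit of \cite{jmw}. The gain in Lemma \ref{lem_labels} was suggested by the lower bound of Katz and Trevisan for locally decodable codes \cite{kt}: few bits cannot answer many different queries. Lemma \ref{lem_one} is a dyadic form of the square function estimates in \cite{jkrw}.

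The Riesz bound of \cite{weigt} is not used. The almost orthogonality that we need for restricted families of dyadic intervals is Lemma \ref{lem_select}, whose bound does not depend on the number of competing functions.

\subsection{Related Topics}

Theorem \ref{theo_main} controls the sizes of the pieces \(S_kf\), but it does not show that their sum is bounded. For \(n=2\) this is known at the symmetric exponent \cite{oai082}, and for larger \(n\) our method does not give it. Commutativity and the linearity of the iterates enter in Lemma \ref{lem_tail}, where they make \(F_j\) independent of \(x_j\). So we also leave the following open.

\begin{que}
Does \eqref{eq_main} hold for all \(r>2\)? Does it hold, for some finite \(r\), for polynomial iterates of transformations that generate a nilpotent group?
\end{que}

\end{document}
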